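# Sharp almost sure well-posedness for derivative and null-form wave equations in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chanillo, Czubak, Mendelson, Nahmod and Staffilani showed that each Picard iterate of a quadratic derivative wave equation on $\mathbb R^{1+2}$ is almost surely finite for Wiener-randomized data in $H^1\times L^2$. They left the existence of solutions open. We determine the existence threshold in every dimension. General polynomial derivative wave equations are almost surely locally well-posed in $H^s\times H^{s-1}$ for $s>1$, and solutions can almost surely fail to exist at $s=1$. Null-form systems are almost surely locally well-posed for $s>1/2$, and this can fail for $s<1/2$. The null-form result includes wave maps into spheres, hyperbolic spaces and compact Lie groups, below the scaling exponent in every dimension $d\ge2$. In all the positive results the Picard iterates themselves converge.

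## 1. Introduction

We work on $\mathbb R^{1+d}$ and write
$$\Box=\partial_t^2-\Delta,\qquad \partial=(\partial_t,\nabla),\qquad u[t]=(u(t),\partial_tu(t)),\qquad \mathcal H^s=H^s\times H^{s-1}.$$
Functions may be vector-valued. A subscript $T$ refers to the time interval $[-T,T]$. The *spectrum* of a function is the support of its spatial Fourier transform.

A *null form* is an expression $Q(\partial u,\partial v)$, where $Q$ is bilinear and $Q(\zeta,\zeta)=0$ whenever $\zeta=(\tau,\xi)\in\mathbb R^{1+d}$ and $|\tau|=|\xi|$. The basic examples are
$$Q_0=\partial_tu\,\partial_tv-\nabla u\cdot\nabla v,\qquad Q_{\mu\nu}=\partial_\mu u\,\partial_\nu v-\partial_\nu u\,\partial_\mu v.$$

Let $\psi\in C_c^\infty((-1,1)^d)$ be real and even, with $\sum_{k\in\mathbb Z^d}\psi(\xi-k)=1$. The *Wiener randomization* [BOP, LM] of a function $\phi$, with random coefficients $g_k$, is
$$f=\sum_{k\in\mathbb Z^d}g_k\,\psi(D-k)\phi. \tag{1.1}$$
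Randomizations of this kind do not improve Sobolev regularity; see [BT].

### Previous results

For deterministic data and $d\ge2$, the equation $\Box u=(\partial u)^2$ is locally well-posed in $\mathcal H^s$ for $s>\max(\frac d2,\frac{d+5}4)$. See [PS, Tat], and [Li] for counterexamples. Null forms lower the threshold to the scaling exponent, $s>d/2$ [KM1, KM2, KS]. The exception is $Q_{\mu\nu}$ in two dimensions, where iteration requires $s>5/4$ [Zh]. For wave maps there is also a critical theory at $s=d/2$ [Tao]. The Fourier–Lebesgue results of [Gr, GN] remain subcritical for scaling.

For random data, [CCMNS] proved that each Picard iterate almost surely has finite energy when $s=1$ and $d=2,3,4$. Their bounds grow with the order of the iterate and do not give a solution.

The best existence theorem I know is Bringmann's [Br]. It treats the nonlinearity $|\nabla u|^2$ for $d=3$ and $s\ge1.984$, and he expects his method to give $s\ge1.7281$ for $d=2$. Bringmann, Lührmann and Staffilani [BLS] solved the wave maps equation for $d=1$ with Brownian data, which have regularity just below $1/2$. I know of no earlier almost sure existence theorem for null-form systems or wave maps below the scaling exponent when $d\ge2$.

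### New results

**Definition.** A *unit-scale random datum* in $H=H^s$ or $H=\mathcal H^s$ is a sum $f=\sum_{k\in\mathbb Z^d}f_k$ of independent symmetric random elements of $H$ with two properties:

* $f_k$ has spectrum in $\Sigma_k=\overline B(k,r_0)\cup\overline B(-k,r_0)$, for a fixed $r_0$;
* $\sum_k\|f_k\|_H^2<\infty$ almost surely.

For $J\ge1$ we put $f_{\le J}=\sum_{|k|\le2^J}f_k$.

This includes (1.1) with random signs, as in [CCMNS], and with Gaussians, as in [Br]. Components may be randomized separately. The reality condition $g_{-k}=\overline{g_k}$ is covered by grouping $k$ with $-k$.

**Theorem 1.** *Let $d\ge1$ and $s>1$. Let $F$ be a polynomial map of degree $r$ with no constant or linear terms, and let $f$ be a unit-scale random datum in $\mathcal H^s$. Almost surely there is $T>0$ such that*
$$\Box u=F(u,\partial u),\qquad u[0]=f$$
*has a unique solution with $u[\cdot]\in C_T\mathcal H^s$ and $(u,\partial u)\in L^r_TL^\infty_x$. The solutions with data $f_{\le J}$ exist on $[-T,T]$. Both these solutions and the Picard iterates converge to $u$ in $C_T\mathcal H^{s'}$ for every $s'<s$.*

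Next consider the null-form system
$$\Box u=\mathcal N(u):=\sum_\iota\Gamma_\iota(u)\,Q_\iota(\partial u^{i_\iota},\partial u^{j_\iota}). \tag{1.2}$$
The sum is finite, the $Q_\iota$ are null forms, and the maps $\Gamma_\iota:\mathbb C^n\to\mathbb C^n$ are entire. To allow manifold-valued data, let $\Phi:\mathbb C^{n'}\to\mathbb C^n$ be entire with $\Phi(0)=0$, and put
$$\Phi_*(f^0,f^1)=\big(\Phi(f^0),D\Phi(f^0)f^1\big).$$
The ordinary Cauchy problem is the case $\Phi=\mathrm{id}$.

**Theorem 2.** *Let $d\ge1$ and $\frac12<s\le1$, and let $f$ be a unit-scale random datum in $\mathcal H^s$. Almost surely there is $T>0$ with the following properties.*

1. *The smooth solutions of (1.2) with data $\Phi_*f_{\le J}$ exist on $[-T,T]$. They converge uniformly, and in $C_T\mathcal H^{s'}$ for every $s'<s$, to a function $u$ with $u[\cdot]\in C_T\mathcal H^s$.*
2. *The function $u$ solves (1.2) in distributions, with data $\Phi_*f:=\lim_J\Phi_*f_{\le J}$. Products are defined by mollification, and are the ordinary ones if $s=1$. The solution is unique among restrictions of elements of the space $Z_X$ of Section 4.*
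3. *The Picard iterates converge to $u$ in the same topologies.*

The case $d=2$, $s=1$, $\Phi=\mathrm{id}$, with constant $\Gamma_\iota$, solves the null-form problem of [CCMNS]. That paper also asks for a randomization that respects a target manifold. Theorem 2 shows that one can randomize in exponential coordinates.

**Corollary 3.** *Let $\mathcal M$ be a sphere, a hyperbolic space, or a closed subgroup of a unitary group, and let $p\in\mathcal M$. Let $d\ge1$ and $\frac12<s\le1$, and let $f$ be a unit-scale random datum in $\mathcal H^s$ whose terms take values in $T_p\mathcal M$. The wave maps equation with data $(\exp_p)_*f$ almost surely has a local $\mathcal M$-valued solution, in the sense of Theorem 2.*

*Proof.* In the standard embeddings, $\exp_p$ is entire and the equation for $u=U-p$ has the form (1.2) with polynomial coefficients. For the sphere and the hyperboloid it is
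$$\Box U=\mp U\Big(\langle U_t,U_t\rangle-\sum_j\langle \partial_jU,\partial_jU\rangle\Big).$$
For groups it is $\Box U=U_tU^*U_t-\sum_j\partial_jU\,U^*\partial_jU$, written in real coordinates. The smooth solutions take values in $\mathcal M$, so their uniform limit does too. ∎

**Theorem 4.** *Use (1.1) with $g_{-k}=\overline{g_k}$. Assume that the $g_k$ in a half-lattice are independent, identically distributed and symmetric, with $0<\mathbb E|g_k|^2<\infty$.*

*(a) For every $d\ge1$ there is a real $\phi\in\mathcal H^1$ such that, almost surely, the problem $\Box u=(\partial_tu)^2$, $u[0]=f$, has no real distributional solution with $u[\cdot]\in C([0,T];\mathcal H^1)$ for any $T>0$.*

*(b) For $d\ge2$, consider the system*
$$\Box u^1=\Box u^2=0,\qquad \Box u^3=\partial_1u^1\partial_2u^2-\partial_2u^1\partial_1u^2.$$
*There is a real $\phi\in\bigcap_{s<1/2}\mathcal H^s$ such that, almost surely, the solutions with data $f_{\le J}$ do not converge in $\mathcal D'((0,T)\times\mathbb R^d)$ for any $T>0$.*

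Thus both thresholds are optimal for these classes of equations and data. Part (a) also shows that, without a null condition, the finite-energy bounds on iterates in [CCMNS] cannot in general be upgraded to existence. We do not treat the endpoint $s=1/2$ or general smooth targets.

### Method

We expand the solution as a power series in the pieces of the data. An input of frequency $2^\nu$ is given the *grade* $\nu^2$, and the terms of total grade $h$ are weighted by $2^{a\sqrt h}$.

A term of grade $h$ has at most $\delta^{-2}$ inputs above frequency $2^{\delta\sqrt h}$. After conditioning on the lower frequencies, it is therefore a polynomial of bounded degree whose coefficients have small spectra. Passing from $L^2_x$ to $L^\infty_x$ then costs only $2^{C\delta\sqrt h}$. This loss is absorbed by the inequality
$$\sqrt{h+h'}\le\sqrt h+\tfrac12\sqrt{h'}\qquad(h'\le h). \tag{1.3}$$
No nonlinear smoothing is needed.

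Several ingredients come from earlier work. Bernstein's inequality is applied to fully expanded iterates in [CCMNS]. Conditioning on low frequencies is central to [Br, DNY1]. Expansion to bounded degree in the frequencies above $N^\delta$ is a feature of random tensor theory [DNY2]. Inequality (1.3) is familiar from Gevrey classes, and Section 4 adapts the null-form calculus of [KM1, KS]. The new ingredients are the grading and the norms of Section 2, which let us sum the entire expansion.

## 2. Graded series

Let $\varepsilon_k$ be independent random signs, independent of $f$. The sequences $(f_k)$ and $(\varepsilon_kf_k)$ have the same law. The good events constructed below depend measurably on the sequence $(\varepsilon_kf_k)$ alone. By Fubini's theorem, we may therefore assume in Theorems 1 and 2 that **the $f_k$ are deterministic and the datum is $\sum_k\varepsilon_kf_k$**. Put
$$K=\Big(\sum_k\|f_k\|_H^2\Big)^{1/2}.$$

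Fix $0<a\le1$, and set
$$\eta=a/8,\qquad\delta=a/(4d),\qquad m=\delta^{-2},\qquad\ell(h)=\lfloor\delta\sqrt h\rfloor.$$
Constants may depend on these parameters.

### 2.1 Norms

Introduce commuting indeterminates $y_k$. The *level* of $y_k$ is $\nu(k)=\min\{\nu\ge1:|k|\le2^\nu\}$. The *grade* of $y^\alpha$ is $\sum_k\alpha_k\nu(k)^2$. There are finitely many monomials of each grade.

A *series* is a formal sum
$$P=\sum_{\alpha\ne0}p_\alpha y^\alpha=\sum_{h\ge1}P_h,$$
where the $p_\alpha$ are deterministic space-time functions and $P_h$ is the part of grade $h$. It is *localized* if the coefficient of $y_{k_1}\cdots y_{k_i}$ always has spectrum in $\Sigma_{k_1}+\dots+\Sigma_{k_i}$. This property is preserved by products and by linear operators that do not enlarge spectra.

Every multi-index can be written uniquely as $2\beta+1_S$, with $S$ a finite set. For a polynomial with coefficients in a Banach space $E$, define
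$$[P]_E=\sum_\beta\Big(\sum_S\|p_{2\beta+1_S}\|_E^2\Big)^{1/2}.$$

Let $P_h^{(l)}$ be the polynomial obtained from $P_h$ by substituting $y_k=\varepsilon_k$ whenever $\nu(k)\le l$. If $l\ge\ell(h)$, every remaining variable has grade greater than $\delta^2h$, so $\deg P_h^{(l)}\le m$. For $a'>0$ define the random quantity
$$|P|_{E,a'}=\sum_{h\ge1}2^{a'\sqrt h}\max_{l\ge\ell(h)}[P_h^{(l)}]_E.$$
A bounded linear operator, applied to coefficients, is bounded for these quantities with the same norm. For large $l$ we have $[P_h^{(l)}]_E=\|P_h(\varepsilon)\|_E$. Hence, if $|P|_{E,a'}<\infty$, the sum $P(\varepsilon)=\sum_hP_h(\varepsilon)$ converges absolutely, and
$$\sum_{h>h_0}\|P_h(\varepsilon)\|_E\le2^{-a'\sqrt{h_0}}|P|_{E,a'}. \tag{2.1}$$

Suppose that the datum has regularity $s$, that $a<s-s_0$, and that $\mathcal L$ maps data of regularity $s_0$ boundedly into $E$. Then, uniformly in $J\le\infty$,
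$$\Big|\sum_{\nu(k)\le J}y_k\mathcal Lf_k\Big|_{E,a}\lesssim K. \tag{2.2}$$
Indeed, at grade $\nu^2$ the bracket norm is either $(\sum_{\nu(k)=\nu}\|\mathcal Lf_k\|_E^2)^{1/2}$ or $\|\mathcal L\sum_{\nu(k)=\nu}\varepsilon_kf_k\|_E$. Both are $O(2^{-(s-s_0)\nu}K)$, because the sets $\Sigma_k$ have bounded overlap.

### 2.2 Products

**Lemma 2.1.** *Suppose that a bilinear map $B$ satisfies*
$$\|B(u,v)\|_{X_3}\lesssim\min\big(\|u\|_{Z_1}\|v\|_{X_2},\ \|u\|_{X_1}\|v\|_{Z_2}\big). \tag{2.3}$$
*Then*
$$|B(P,P')|_{X_3,a}\lesssim|P|_{Z_1,a/2}|P'|_{X_2,a}+|P|_{X_1,a}|P'|_{Z_2,a/2}.$$
*If the four quantities on the right are finite, then $B(P,P')(\varepsilon)=B(P(\varepsilon),P'(\varepsilon))$.*

*Proof.* We first show that a bilinear map of norm at most one satisfies
$$[B(R,R')]\le2^m[R][R'] \tag{2.4}$$
for polynomials with $\deg R+\deg R'\le m$.

Multiplication by $y^{2\beta}$ preserves the bracket norm. By the triangle inequality we may therefore assume $R=\sum r_Sy^S$ and $R'=\sum r'_Sy^S$, where $y^S=\prod_{k\in S}y_k$. The monomial $y^Sy^{S'}$ determines $I=S\cap S'$ and $S\triangle S'$, so it arises from at most $2^m$ pairs $(S,S')$. Thus
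$$[B(R,R')]\le2^{m/2}\sum_I\Big(\sum_{S\supset I}\|r_S\|^2\Big)^{1/2}\Big(\sum_{S'\supset I}\|r'_{S'}\|^2\Big)^{1/2}.$$
Each $S$ has $2^{|S|}$ subsets, so Cauchy–Schwarz in $I$ gives (2.4).

Now let $l\ge\ell(h+h')$. The degrees of $P_h^{(l)}$ and $P_{h'}'^{(l)}$ sum to at most $m$, and $l\ge\max(\ell(h),\ell(h'))$. Apply (2.4) with the factor of smaller grade in its $Z$ space. Multiply by $2^{a\sqrt{h+h'}}$, use (1.3), and sum over $h,h'$. The last assertion follows from absolute convergence. ∎

### 2.3 The probabilistic estimate

A pair $(X,Z)$ of Banach spaces of space-time distributions is a *Bernstein pair* if it has the following two properties.

**(B1)** If $u\in X$ has spectrum in a compact set $\Theta\subset\overline B(0,R)$, with $R\ge1$, then $u\in Z$ and
$$\|u\|_Z\lesssim(1+|\Theta|)^{1/2}R^\eta\|u\|_X.$$

**(B2)** For finite families $z_S\in Z$,
$$\mathbb E\Big\|\sum_{|S|\le m}\varepsilon^Sz_S\Big\|_Z^2\lesssim\sum_S\|z_S\|_Z^2.$$

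Bonami's inequality [Bo] states that, for scalars $c_S$ and $2\le q<\infty$,
$$\Big\|\sum_{|S|\le m}c_S\varepsilon^S\Big\|_{L^q(\mathbb P)}\le(q-1)^{m/2}\Big(\sum_S|c_S|^2\Big)^{1/2}.$$
By Minkowski's inequality, (B2) therefore holds in every mixed Lebesgue space with exponents in $[2,q]$. It passes to subspaces and to $\ell^2$ sums of such spaces.

Call a deterministic family $\mathcal F$ of localized series *small* if $\#\{P_h:P\in\mathcal F\}\le C_0h^{C_0}$ for all $h$.

**Proposition 2.2.** *Let $(X,Z)$ be a Bernstein pair and $\mathcal F$ a small family with coefficients in $X$. There is a random variable $\Lambda\ge1$ with $\mathbb E\Lambda\le C$ such that*
$$|P|_{Z,a/2}\le\Lambda|P|_{X,a}\qquad\text{for all }P\in\mathcal F.$$
*The constant $C$ depends only on $a,d,r_0,C_0$ and the constants in (B1) and (B2).*

*Proof.* Fix $P$ and $h$, and put $\ell=\ell(h)$. Consider the coefficient of $y_{k_1}\cdots y_{k_i}$ in $P_h^{(\ell)}$. Here $i\le m$ and $|k_j|\le2^{\sqrt h}$. This coefficient comes from monomials of degree at most $h$ whose other variables have level at most $\ell$. Its spectrum therefore lies in at most $2^m$ balls of radius $h(2^\ell+r_0)$, centered at the points $\pm k_1\pm\dots\pm k_i$. Since $d\delta/2+\eta=a/4$, (B1) gives
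$$[P_h^{(\ell)}]_Z\lesssim h^{d/2+\eta}\,2^{a\sqrt h/4}\,[P_h^{(\ell)}]_X. \tag{2.5}$$

Let $\mathbb E_\ell$ denote expectation conditional on the signs of level at most $\ell$. Write $P_h^{(\ell)}=\sum_{\beta,S}r_{\beta,S}\,y^{2\beta+1_S}$. For $l\ge\ell$, split each $S$ into its part $S'$ of level at most $l$ and the remainder $S''$. Then
$$[P_h^{(l)}]_Z\le\sum_\beta\Big(\sum_{S''}\Big\|\sum_{S'}\varepsilon^{S'}r_{\beta,S'\cup S''}\Big\|_Z^2\Big)^{1/2}.$$
The coefficients $r_{\beta,S}$ depend only on the conditioned signs. Jensen's inequality and (B2) give
$$\mathbb E_\ell[P_h^{(l)}]_Z\lesssim[P_h^{(\ell)}]_Z. \tag{2.6}$$

There are at most $1+\sqrt h$ different polynomials $P_h^{(l)}$. With the convention $0/0=0$, the ratio
$$\lambda(P_h)=\frac{\max_{l\ge\ell}[P_h^{(l)}]_Z}{[P_h^{(\ell)}]_X}$$
therefore satisfies $\mathbb E\lambda(P_h)\lesssim h^{d/2+\eta+1/2}2^{a\sqrt h/4}$, by (2.5) and (2.6). Take
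$$\Lambda=1+\sum_h2^{-a\sqrt h/2}\max_{P\in\mathcal F}\lambda(P_h).$$
Its expectation is bounded because $\mathcal F$ is small. The required inequality holds grade by grade. ∎

For finitely many pairs and families we use the sum of the corresponding variables $\Lambda$. If $P$ and $P'$ belong to these families and $B$ satisfies (2.3), we obtain
$$|B(P,P')|_{X_3,a}\le C\Lambda\,|P|_{X_1,a}\,|P'|_{X_2,a}. \tag{2.7}$$
This holds even though $B$ need not be bounded from $X_1\times X_2$ to $X_3$.

## 3. Proof of Theorem 1

We prove a more general statement.

**Theorem 3.1.** *Let $A(\xi)$ be a continuous matrix-valued function with $\sup_{|t|\le1,\,\xi}|e^{tA(\xi)}|<\infty$. Let $F$ be a polynomial map of degree $r$ with no constant or linear terms. Let $f$ be a unit-scale random datum in $H^\sigma(\mathbb R^d)$, with $\sigma>0$. Almost surely there is $T>0$ such that*
$$\partial_tv=A(D)v+F(v),\qquad v(0)=f$$
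*has a unique mild solution in $C_TH^\sigma\cap L^r_TL^\infty_x$. The solutions with data $f_{\le J}$ exist on $[-T,T]$. They and the Picard iterates converge to $v$ in $C_TH^{\sigma'}$ for every $\sigma'<\sigma$.*

Theorem 1 follows by taking $\sigma=s-1$ and $v=(u,w_0,w)$, with
$$\partial_tu=w_0,\qquad\partial_tw_0=\operatorname{div}w+F(u,w_0,w),\qquad\partial_tw=\nabla w_0.$$
This system preserves the constraint $w=\nabla u$. With $v=(u,\bar u)$, Theorem 3.1 also covers nonlinear Schrödinger equations with any odd power, in any dimension, for every $\sigma>0$.

*Proof.* Choose $0<a<\min(\sigma,1)$ and $q>\max(2r,d/\eta)$. For $T\le1$ and $1\le i\le r$, put
$$X=C_TL^2_x,\qquad X_i=L_T^{q/i}L^2_x,\qquad Z_i=L_T^{q/i}W_x^{\eta,q},$$
where $W^{\eta,q}$ is the Bessel potential space. By Bernstein's inequality, each $(X_i,Z_i)$ is a Bernstein pair, uniformly in $T$. Since $W^{\eta,q}\subset L^\infty$, multiplication satisfies (2.3) from $(X_1,Z_1)\times(X_i,Z_i)$ to $X_{i+1}$ for $i<r$. The Duhamel operator maps $X_i$ to $X$ with norm $O(T^{1/2})$, and $X\subset X_1$ uniformly in $T$.

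For $J\le\infty$, define the formal iterates by $V^{0,J}=0$ and
$$V^{j+1,J}=\sum_{\nu(k)\le J}y_ke^{tA(D)}f_k+\int_0^te^{(t-t')A(D)}F(V^{j,J})\,dt'.$$
They are localized. The grade $h$ part of $F(V)$ involves only lower grades of $V$. By induction,
$$V_h^{j,J}\ \text{ depends only on }\ \min(j,h)\ \text{ and }\ \min(J,h). \tag{3.1}$$
This defines $V^{\infty,J}$. It also shows that, for each $i\le r$, the monomials of degree $i$ in the components of $V^{j,J}$ form a small family as $j,J\le\infty$ vary.

Let $\Lambda=\Lambda_T$ be given by Proposition 2.2 for these families. By (2.2) and repeated use of (2.7),
$$|V^{j+1,J}|_{X,a}\le CK+T^{1/2}G\big(\Lambda|V^{j,J}|_{X,a}\big),$$
where $G$ is an increasing polynomial independent of $T$. Set
$$M=CK+1,\qquad\Omega_T=\{T^{1/2}G(\Lambda_TM)\le1\}.$$
Since $\mathbb E\Lambda_T$ is bounded uniformly in $T$, Markov's inequality gives $\mathbb P(\Omega_T)\to1$ as $T\to0$. The union of the events $\Omega_T$ over dyadic $T$ therefore has probability one.

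On $\Omega_T$, induction gives $|V^{j,J}|_{X,a}\le M$ for finite $j$. Fatou's lemma extends this to $j=\infty$. Also $|V^{j,J}|_{Z_1,a/2}\lesssim\Lambda M$. By Lemma 2.1, the functions $v^{j,J}=V^{j,J}(\varepsilon)$ are the actual Picard iterates, and $v^{\infty,J}$ is a solution. By (2.1) and (3.1), the map $(j,J)\mapsto v^{j,J}$ is continuous from $(\mathbb N\cup\{\infty\})^2$ to $X\cap Z_1$.

It remains to recover the full regularity. Moser's inequality states that
$$\|F(v)\|_{H^\sigma}\lesssim(1+\|v\|_{L^\infty})^{r-1}\|v\|_{H^\sigma}.$$
Together with the bound in $Z_1$, it gives, for $T'\le T$,
$$\|v^{j+1,J}\|_{C_{T'}H^\sigma}\le CK+CT'^{1/2}(1+\Lambda M)^{r-1}\|v^{j,J}\|_{C_{T'}H^\sigma}.$$
For small $T'$, all iterates and their limits are thus bounded in $L^\infty_{T'}H^\sigma$. Duhamel's formula gives continuity in $H^\sigma$, and interpolation gives the stated convergence. Uniqueness follows from Gronwall's inequality in $L^2$. ∎

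## 4. Deterministic estimates for null forms

Fix
$$\tfrac12<b<c<s_0<s\le1,\qquad0<a<s-s_0.$$
Choose $q<\infty$ so large that $d/q<\eta/2$ and $1/q<s_0-c$. In particular, $1/q<\min(b,s_0+b-1)$. In this section $E=L^q_tL^2_x(\mathbb R^{1+d})$ and $\rho\in\{s_0,s\}$.

### 4.1 Spaces

For dyadic $1\le L\le N$, let $\Pi_{N,L}$ be the space-time Fourier projection onto
$$\mathcal R_{N,L}=\{N\le1+|\tau|+|\xi|<2N,\quad L\le1+\big||\tau|-|\xi|\big|<2L\}.$$

For every real Borel function $g$, the multiplier $1_{\tau>g(\xi)}$ is bounded on $E$, uniformly in $g$. Indeed, it is conjugate by $e^{itg(D)}$ to the Riesz projection on $L^q(\mathbb R;L^2)$. Consequently
$$\|\Pi_{N,L}\|_{E\to E}\lesssim1,\qquad\|\Box^{-1}\Pi_{N,L}\|_{E\to E}\lesssim(NL)^{-1}\quad\text{if }L\ge2. \tag{4.1}$$
For the second bound, note that the symbol is $O((NL)^{-1})$. For fixed $\xi$, its superlevel and sublevel sets consist of boundedly many intervals in $\tau$. The layer-cake formula then gives the bound.

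Let $X^\rho$ and $Y^\rho$ consist of the distributions $u=\sum u_{N,L}$, with blocks $u_{N,L}\in\Pi_{N,L}E$, for which
$$\sum_{N,L}\mathsf w(N,L)^2\|u_{N,L}\|_E^2<\infty.$$
This sum defines the squared norm. The weights are
$$\mathsf w=N^\rho L^b\ \text{ for }X^\rho,\qquad\mathsf w=N^{\rho-1}L^{c-1}\ \text{ for }Y^\rho.$$
Write $X=X^{s_0}$ and $Y=Y^{s_0}$.

For dyadic $\theta\le1$, fix a partition $\mathcal C_\theta$ of $S^{d-1}$ into caps of diameter $O(\theta)$, such that each ball of radius $\theta$ meets $O(1)$ caps. Take $\mathcal C_1=\{S^{d-1}\}$. Put $\omega(\tau,\xi)=\operatorname{sgn}(\tau)\xi/|\xi|$, and let $\Pi_\kappa$ be the multiplier $1_\kappa(\omega(\tau,\xi))$. For a block, set
$$\|u_{N,L}\|_*^2=\sum_{L/N\le\theta\le1}\big\|\langle D\rangle^{\eta/2}\Pi_\kappa u_{N,L}\big\|^2_{L^q_t\,\ell^2_{\kappa\in\mathcal C_\theta}\,L^q_x}.$$
By Sobolev embedding, this controls $\|\Pi_\kappa u_{N,L}\|_{L^q_t\ell^2_\kappa L^\infty_x}$ at each of these scales. Define $Z_X\subset X$ by
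$$\|u\|_{Z_X}^2=\|u\|_X^2+\sum_{N,L}\mathsf w(N,L)^2\|u_{N,L}\|_*^2,$$
using the weight of $X$. Define $Z_Y\subset Y$ in the same way.

The pairs $(X,Z_X)$ and $(Y,Z_Y)$ are Bernstein pairs. Property (B2) follows from the form of the norms. For (B1), splitting according to the sign of $\tau$ and using orthogonality in $x$ gives
$$\|\Pi_\kappa u\|_{L^q_t\ell^2_\kappa L^2_x}\lesssim\|u\|_E.$$
Bernstein's inequality in $x$ then costs $(1+|\Theta|)^{1/2}R^{\eta/2}$. Finally, nonzero blocks have $N\lesssim L+R$, so only $O(\log2R)$ scales $\theta$ occur.

In all these spaces, finite sums of blocks are dense and mollifications converge in norm.

### 4.2 Bilinear estimates

**Lemma 4.1.** *Estimate (2.3) holds, with $Z_X$ attached to $X$ and $Z_Y$ attached to $Y$, for the following maps:*

1. *multiplication $X\times X\to X$;*
2. *multiplication $X\times Y\to Y$;*
3. *every null form $X\times X\to Y$.*

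*In each case, with superscript $s$ denoting the corresponding space at regularity $s$, we also have*
$$\|B(u,v)\|_{X_3^s}\lesssim\|u\|_{Z_1}\|v\|_{X_2^s}+\|u\|_{X_1^s}\|v\|_{Z_2}. \tag{4.2}$$

*Proof.* Consider input blocks $u_1,u_2$ and an output block. Denote their indices by $(N_i,L_i)$ and their weights at regularity $s_0$ by $\mathsf w_i$, for $i=1,2,3$. Label the inputs so that $N_1\ge N_2$. A nonzero interaction requires
$$N_i\lesssim N_j+N_k,\qquad L_i\lesssim L_j+N_k\qquad\text{whenever }\{i,j,k\}=\{1,2,3\}. \tag{4.3}$$
Thus we are in one of two cases:
$$\text{(I)}\quad N_3\sim N_1,\qquad\qquad\text{(II)}\quad N_3\lesssim N_1\sim N_2.$$

We will prove
$$\|\Pi_{N_3,L_3}B(u_1,u_2)\|_E\lesssim\mu N_2^{1/q}\min\big(\|u_1\|_*\|u_2\|_E,\ \|u_1\|_E\|u_2\|_*\big), \tag{4.4}$$
with a factor $\mu$ satisfying
$$\mu\,\mathsf w_3\lesssim N_2^{c-s_0}\,\mathsf w_1\mathsf w_2. \tag{4.5}$$

These two bounds imply the lemma. By (4.3), the ratios $N_3/N_1$ and $L_3/L_1$ lie between $(CN_2)^{-1}$ and $CN_2$. For fixed $(N_2,L_2)$, Schur's test in the other indices therefore costs $O(\log^2 2N_2)$. The remaining sum over $L_2\le N_2$ converges because $1/q+c-s_0<0$. For (4.2), also use $N_3^{s-s_0}\lesssim N_1^{s-s_0}$ and place $u_2$ in the $*$ norm.

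**Products.** Estimate (4.4) holds with $\mu=1$. Use Hölder's inequality, with either factor in $L^\infty_x$, and apply Bernstein's inequality in time to $u_2$.

For map 1, (4.5) follows from $N_3^{s_0}L_3^b\lesssim N_1^{s_0}L_1^bN_2^b$ and $b<c$.

For map 2 there are three possibilities.

* In case (I) with $u_1\in Y$, we have $\mathsf w_3/\mathsf w_1\sim(L_1/L_3)^{1-c}\lesssim N_2^{1-c}\le N_2^c$.
* In case (I) with $u_2\in Y$, we have $\mathsf w_3/\mathsf w_1\lesssim N_1^{-1}\le N_2^{2c-2}\le N_2^{c-1}L_2^{c-1}$.
* In case (II) the inputs have comparable frequencies, so we may assume $u_1\in Y$. Since $L_1\lesssim L_2N_3$ and $s_0>c$,
$$\mathsf w_3/\mathsf w_1\lesssim N_3^{s_0-1}N_2^{1-s_0}(L_2N_3)^{1-c}\lesssim(N_2L_2)^{1-c}\le N_2^cL_2^b.$$

Each of these implies (4.5).

**Null forms.** Let $L=\max(L_1,L_2,L_3)$, and choose a dyadic $\theta\le1$ with
$$\theta^2\sim\min\Big(1,\frac{L(N_3+L)}{N_1N_2}\Big).$$
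In case (I), $\theta^2\sim\min(1,L/N_2)$. In case (II), $\theta\gtrsim L/N_1$. We may therefore arrange that $\theta\ge L_i/N_i$ for $i=1,2$.

Interacting frequencies $\zeta_1+\zeta_2=\zeta_3$ satisfy
$$|\omega(\zeta_1)-\omega(\zeta_2)|\lesssim\theta. \tag{4.6}$$
This is trivial unless $\theta\ll1$, in which case $|\xi_i|\sim N_i$ for $i=1,2$. Replace $\tau_i$ by $\operatorname{sgn}(\tau_i)|\xi_i|$. The sum $(\tau',\xi')$ of the two resulting null vectors is within $O(L)$ of $\zeta_3$. Hence
$$|\xi_1||\xi_2|\,|\omega(\zeta_1)-\omega(\zeta_2)|^2=\big|\tau'^2-|\xi'|^2\big|\lesssim L(N_3+L),$$
which proves (4.6).

Decompose both inputs using $\mathcal C_\theta$. By (4.6), only pairs of caps $\kappa,\kappa'$ at distance $O(\theta)$ contribute. Choose $\omega_\kappa\in\kappa$ and put $n_\kappa=(1,\omega_\kappa)$. The Fourier support of $\Pi_\kappa u_i$ lies in a box centered at the origin, of length $O(N_i)$ along $n_\kappa$ and width $O(N_i\theta)$ in the orthogonal directions. It follows that
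$$\partial\Pi_\kappa u_i=N_i\big(n_\kappa g_{i,\kappa}+\theta G_{i,\kappa}\big),$$
where $g_{i,\kappa}$ and $G_{i,\kappa}$ are convolutions of $\Pi_\kappa u_i$ with kernels of $L^1_{t,x}$ norm $O(1)$.

The kernels for different caps can be taken to be spatial rotations of one another. Their $L^1_x$ norms at a given time are then independent of $\kappa$. These convolutions are therefore bounded on $L^q_t\ell^2_\kappa L^p_x$ for $p=2$ and $p=\infty$.

For contributing caps, the null condition gives
$$Q(n_\kappa,n_{\kappa'})=Q(n_\kappa,n_{\kappa'}-n_\kappa)=O(\theta).$$
Now use Hölder's inequality in $x$, Cauchy–Schwarz in $\kappa$, and Bernstein's inequality in time for the second factor. This gives (4.4) with $\mu=N_1N_2\theta$.

To check (4.5), note that $L^{1-c}\le L_3^{1-c}L_1^bL_2^b$.

* In case (I), $\theta\lesssim(L/N_2)^{1-c}$. Hence $\mu\mathsf w_3\lesssim N_1^{s_0}N_2^cL_1^bL_2^b$.
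* In case (II) with $L\lesssim N_3$, we have $\mu\lesssim N_1(LN_3)^{1/2}\lesssim N_1N_3^cL^{1-c}$. Hence
$$\mu\mathsf w_3\lesssim N_1N_3^{s_0+c-1}L_1^bL_2^b\lesssim N_1^{s_0+c}L_1^bL_2^b.$$
* In case (II) with $L\gg N_3$, (4.3) forces $L_1\sim L_2\sim L$. Hence $\mu\mathsf w_3\lesssim N_1L\lesssim N_1^{s_0+c}L_1^bL_2^b$.

This proves (4.5) in all cases. ∎

The three maps extend by density whenever one factor lies in its $Z$ space. Each extension is the limit of the pointwise expression applied to mollified factors. In particular, the extensions are local, and they agree with the pointwise expressions when the factors appearing in them are continuous.

### 4.3 Linear estimates

Fix $\chi\in C_c^\infty((-2,2))$ equal to one on $[-1,1]$. Let $\mathcal W\phi$ be $\chi(t)$ times the free wave with data $\phi$.

**Lemma 4.2.**

1. *The map $u\mapsto u[\cdot]$ is bounded from $X^\rho$ to $C_b(\mathbb R;\mathcal H^\rho)$. Also $Z_X\subset C_b(\mathbb R^{1+d})$.*
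2. *The map $\mathcal W:\mathcal H^\rho\to X^\rho$ is bounded.*
3. *For dyadic $T\le\frac12$ there is a linear operator $\mathcal I_T$, independent of $\rho$ and not enlarging spectra, such that*
$$\|\mathcal I_TF\|_{X^\rho}\lesssim T^{c-b}\|F\|_{Y^\rho},\qquad(\mathcal I_TF)[0]=0,\qquad\Box\mathcal I_TF=F\ \text{ for }|t|<T.$$

*Proof.* Split a block according to the sign of $\tau$, apply $e^{\mp it|D|}$, and use Bernstein's inequality in time. This gives $\|u_{N,L}\|_{L^\infty_tL^2_x}\lesssim L^{1/q}\|u_{N,L}\|_E$. Therefore
$$\sup_t\|u_{N,L}[t]\|_{\mathcal H^\rho}\lesssim\begin{cases}N^\rho L^{1/q}\|u_{N,L}\|_E,&L\ll N,\\ N^{1+1/q}\|u_{N,L}\|_E,&L\sim N.\end{cases}$$
Blocks of the first kind have $\langle\xi\rangle\sim N$. They sum by orthogonality in $N$ and by $b>1/q$. Blocks of the second kind sum because $\rho+b>1+1/q$. Also $\|u_{N,L}\|_{L^\infty_{t,x}}\lesssim N^{1/q}\|u_{N,L}\|_*$. This proves part 1.

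For the other parts we use an auxiliary estimate. Let $\lambda\ge1$ be dyadic. For dyadic $M\ge\lambda$, suppose that $w_M$ has spectrum in $\{\lambda+|\xi|\sim M\}$ and that
$$\lambda\|(w_M,\partial w_M)\|_E+\|\Box w_M\|_E\le A_M.$$
We claim that
$$\Big\|\sum_Mw_M\Big\|_{X^\rho}\lesssim\lambda^{b-1}\big\|M^{\rho-1}A_M\big\|_{\ell^2_M}. \tag{4.7}$$

By Bernstein's inequality and (4.1),
$$\|\Pi_{N,L}w_M\|_E\lesssim\frac{A_M}{N\max(\lambda,L)}.$$
If $N\gg M$, only $L\sim N$ occurs. If $N\ll M$, the block vanishes unless $M\sim\lambda$. Consequently
$$\sum_LN^\rho L^b\|\Pi_{N,L}w_M\|_E\lesssim\lambda^{b-1}M^{\rho-1}A_M\min\big((M/N)^{2-\rho-b},(N/M)^{\rho+b-1}\big).$$
Since $1<\rho+b<2$, Schur's test gives (4.7).

Part 2 follows by applying (4.7), with $\lambda=1$, to the spatial dyadic pieces of $\mathcal W\phi$.

For part 3, put $\lambda=1/T$ and $w'=\sum_{L\ge\lambda}\Box^{-1}F_{N,L}$. By (4.1), $\|w'\|_{X^\rho}\lesssim\lambda^{b-c}\|F\|_{Y^\rho}$. Group the remaining blocks as
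$$F_M=\sum_{L<\lambda,\ \max(N,\lambda)=M}F_{N,L}.$$
The spectrum of $F_M$ lies in $\{\lambda+|\xi|\sim M\}$. Since $\rho\le1$ and $c<1$, summing geometric series gives
$$\big\|M^{\rho-1}\|F_M\|_E\big\|_{\ell^2_M}\lesssim\lambda^{1-c}\|F\|_{Y^\rho}.$$
Set
$$w_M=\chi(t/T)\int_0^t\frac{\sin((t-t')|D|)}{|D|}F_M(t')\,dt'.$$
On $|t|\le2T$, the integral has $E$ norm $O(T^2\|F_M\|_E)$, and its first derivatives have norm $O(T\|F_M\|_E)$. Thus (4.7) applies with $A_M\lesssim\|F_M\|_E$. The operator
$$\mathcal I_TF=w'-\mathcal W(w'[0])+\sum_Mw_M$$
has all the stated properties. ∎

## 5. Proof of Theorem 2

**Bounds for the series.** For $J\le\infty$, define
$$z^J=\sum_{\nu(k)\le J}y_k\mathcal Wf_k,\qquad U^{0,J}=0,\qquad U^{j+1,J}=\mathcal W\big(\Phi(z^J)[0]\big)+\mathcal I_T\mathcal N(U^{j,J}).$$
Here $\Phi$ and $\Gamma_\iota$ are expanded in Taylor series. Abbreviate $Q_\iota(\partial U^{i_\iota},\partial U^{j_\iota})$ to $Q_\iota[U]$. The terms $z^\gamma$ and $U^\gamma Q_\iota[U]$ are formed by multiplying by one component at a time, in a fixed order.

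Only finitely many Taylor terms contribute to each grade. By (B1) and Lemmas 4.1 and 4.2, all these series are localized, with coefficients in $X$ or $Y$ as appropriate. Property (3.1) holds for $U^{j,J}$ and defines $U^{\infty,J}$.

Apply Proposition 2.2 to two families:

* in $(X,Z_X)$, all components of $U^{j,J}$ and all nonconstant monomials $(z^J)^\gamma$;
* in $(Y,Z_Y)$, all series $(U^{j,J})^\gamma Q_\iota[U^{j,J}]$.

Both families are small, by (3.1) and because terms with $|\gamma|>h$ do not contribute to grade $h$. We obtain $\Lambda=\Lambda_T$ with $\mathbb E\Lambda_T$ bounded uniformly in $T$.

By (2.2) and (2.7), for $U=U^{j,J}$,
$$\Lambda|(z^J)^\gamma|_{X,a}\le(C\Lambda K)^{|\gamma|},\qquad\Lambda\big|U^\gamma Q_\iota[U]\big|_{Y,a}\le\big(C\Lambda|U|_{X,a}\big)^{|\gamma|+2}. \tag{5.1}$$
Since $\Phi$ and $\Gamma_\iota$ are entire, there is a finite increasing function $G$, independent of $T$, such that
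$$|U^{j+1,J}|_{X,a}\le G(\Lambda K)+T^{c-b}G\big(\Lambda|U^{j,J}|_{X,a}\big).$$
We take $G$ large enough that (5.2) below also holds. Set
$$M=G(\Lambda K)+1,\qquad\Omega_T=\{T^{c-b}G(\Lambda M)\le\tfrac12\}.$$
Again $\mathbb P(\Omega_T)\to1$, so it suffices to work on one event $\Omega_T$. There, induction and Fatou's lemma give $|U^{j,J}|_{X,a}\le M$ for all $j,J\le\infty$.

**Convergence.** Put $u^{j,J}=U^{j,J}(\varepsilon)$. By (2.1) and (3.1), the map $(j,J)\mapsto u^{j,J}$ is continuous from $(\mathbb N\cup\{\infty\})^2$ to $Z_X$. By Lemma 2.1 and (5.1), evaluation at $\varepsilon$ commutes with $\Phi$ and $\mathcal N$. Thus, on $|t|<T$, the $u^{j,J}$ are the Picard iterates and $u^{\infty,J}$ solves (1.2).

For finite $J$, the grade $h$ parts have spectrum in $\{|\xi|\le h(2^J+r_0)\}$. By (2.1), every spatial derivative of $u^{\infty,J}$ lies in $X$. The equation then gives smoothness in time. Hence $u^{\infty,J}$ is the classical solution with data $\Phi_*f_{\le J}$.

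Set $u=u^{\infty,\infty}$. By Lemma 4.2, both $u^{\infty,J}$ and $u^{j,\infty}$ converge to $u$ uniformly and in $C_T\mathcal H^{s_0}$.

**Full regularity.** Proposition 2.2 and (5.1) bound the evaluated monomials in $Z_X$ and $Z_Y$ by the right sides of (5.1). Apply (4.2) inductively in $|\gamma|$ and sum the Taylor series. This gives
$$\|\Phi(z^J(\varepsilon))\|_{X^s}\le G(\Lambda K)K,\qquad\|\mathcal I_T\mathcal N(u^{j,J})\|_{X^s}\le T^{c-b}G(\Lambda M)\|u^{j,J}\|_{X^s}. \tag{5.2}$$
On $\Omega_T$ the iterates are therefore uniformly bounded in $X^s$. By Fatou's lemma, so are their limits. Lemma 4.2 gives $u[\cdot]\in C_T\mathcal H^s$, and interpolation gives convergence for every $s'<s$.

If $s=1$, then $\partial u\in C_tL^2_x$ and $u$ is bounded and continuous. The mollified products therefore converge to the ordinary ones.

**Uniqueness.** Suppose that $\tilde u\in Z_X$ solves the same problem on $|t|<T$. By Lemma 4.1, $\mathcal N(\tilde u)\in Y$ is well defined. Put $w=\tilde u-u$. Expand the difference of the null forms bilinearly, and then repeatedly use
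$$\tilde u^i\tilde F-u^iF=\tilde u^i(\tilde F-F)+w^iF,$$
where $F=u^\gamma Q_\iota[u]\in Z_Y$ and $\tilde F=\tilde u^\gamma Q_\iota[\tilde u]\in Y$. Lemma 4.1 and (5.1) give
$$\mathcal N(\tilde u)-\mathcal N(u)=\mathcal Aw,$$
where $\mathcal A:X\to Y$ is bounded, linear and local.

Choose a dyadic $T'\le T$ with $\|\mathcal I_{T'}\mathcal A\|_{X\to X}<1$. Locality and uniqueness for the linear wave equation give $w=(\mathcal I_{T'}\mathcal A)^jw$ on $|t|<T'$, for every $j$. So $w$ vanishes there. The spaces are invariant under time translation, so the same argument shows that $\{t\in(-T,T):w[t]=0\}$ is open. This set is also closed, and hence $w=0$ on $|t|<T$. ∎

## 6. Proof of Theorem 4

Near the origin, $\psi=1$ and its other integer translates vanish. Choose a Schwartz function $\varphi\ge0$ on $\mathbb R$ with $\int\varphi=1$ and with spectrum in a small subinterval of $(-\frac12,\frac12)$. Put $\varphi_d(x)=\prod_i\varphi(x_i)$. If the spectrum is small enough, randomization simply multiplies $\varphi_de^{ik\cdot x}$ by $g_k$. Write $N_j=4^j$ and $\gamma_j=g_{N_je_1}$.

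### Part (a)

Take
$$\phi=\Big(0,\ \varphi_d(x)\sum_{j\ge1}j^{-1}\cos(N_jx_1)\Big)\in\mathcal H^1.$$
Suppose that $u$ is a real solution on $[0,T]$ with the randomized data. Write $x=(x_1,x')$ and set $w(t,x_1)=\int u\,\varphi_{d-1}(x')\,dx'$. If $d=1$, set $w=u$. By Jensen's inequality,
$$(\partial_t^2-\partial_1^2)w=\int u_t^2\,\varphi_{d-1}\,dx'+\int u\,\Delta\varphi_{d-1}\,dx'\ge w_t^2-C.$$
Here the second integral is bounded in $H^1(\mathbb R)\subset L^\infty(\mathbb R)$, and both integrals are locally integrable functions of $(t,x_1)$. The data of $w$ are $(0,p)$, where
$$p(x)=c_0\varphi(x)\sum_jj^{-1}|\gamma_j|\cos(N_jx+\arg\gamma_j)\in L^2(\mathbb R),\qquad c_0>0.$$

We first show that $p$ must be essentially bounded above. Put $w_\pm=w_t\mp\partial_1w$. Integrating the equation for $w_-$ along characteristics gives $w_-(t,x)\ge p(x+t)-C$ almost everywhere. For almost every $x$, the function $y(t)=w_+(t,x+t)$ is absolutely continuous on $[0,T]$, with $y(0)=p(x)$. Since
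$$2w_t(t,x+t)\ge y(t)+p(x+2t)-C,$$
we obtain
$$y'\ge\tfrac18\max(y,0)^2-p(x+2t)^2-C.$$
As $p\in L^2$, it follows that
$$y(t)\ge p(x)-C'+\frac18\int_0^t\max(y,0)^2\,dt',$$
with $C'$ independent of $x$. Comparison with the equation $y'=y^2/8$ forces $p(x)\le C'+8/T$ for almost every $x$.

On the other hand, consider the Riesz products
$$R_n(x)=\prod_{j\le n}\big(1+\cos(N_jx+\arg\gamma_j)\big)\ge0.$$
An integer has at most one representation $\sum_j\sigma_j4^j$ with $\sigma_j\in\{-1,0,1\}$. Both $\varphi$ and $\varphi^2$ have spectrum in $(-1,1)$. Therefore
$$\int\varphi R_n\,dx=1,\qquad\int p\,\varphi R_n\,dx=\frac{c_0}2\|\varphi\|_{L^2}^2\sum_{j\le n}\frac{|\gamma_j|}j.$$
The last sum diverges almost surely, by the strong law of large numbers and summation by parts. So almost surely $p$ is not essentially bounded above, and no solution exists. ∎

### Part (b)

Define the real datum $\phi$ by
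$$(u^1+iu^2)(0)=\varphi_d\sum_{j\ge1}N_j^{-1/2}e^{iN_jx_1},$$
with $u^3(0)=0$ and all velocities zero. It belongs to $\mathcal H^s$ for every $s<1/2$. The solution with data $f_{\le2n}$ satisfies
$$w:=u^1+iu^2=\sum_{j\le n}\gamma_jw_j,\qquad w_j=N_j^{-1/2}\cos(t|D|)\big(\varphi_de^{iN_jx_1}\big),$$
and $\Box u^3=\operatorname{Im}(\partial_1\bar w\,\partial_2w)$.

Passing from $n-1$ to $n$ changes $\Box u^3$ by $|\gamma_n|^2\operatorname{Im}(\partial_1\bar w_n\,\partial_2w_n)$ plus cross terms. The cross terms have spectrum in $\{|\xi_1|\ge N_n/2\}$. Almost surely their $L^\infty_tL^1_x$ norms grow at most polynomially in $N_n$. They therefore tend to zero in distributions.

For bounded $\xi$ we have $|Ne_1+\xi|=N+\xi_1+O(N^{-1})$. Hence, locally uniformly in time,
$$N_n^{1/2}w_n=\frac12\sum_\pm e^{iN_n(x_1\pm t)}\varphi_d(x\pm te_1)+O_{L^2_x}(N_n^{-1}),$$
and the error has spectrum within $O(1)$ of $N_ne_1$. By the Riemann–Lebesgue lemma,
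$$\operatorname{Im}(\partial_1\bar w_n\,\partial_2w_n)\longrightarrow-\frac14\sum_\pm(\varphi_d\,\partial_2\varphi_d)(x\pm te_1)$$
in distributions. The limit is nonzero on every slab $(0,T)\times\mathbb R^d$. Almost surely $\gamma_n$ does not tend to zero. The increments of $\Box u^3$ therefore do not tend to zero, and the solutions cannot converge. ∎
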